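\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\rr}{{\mathbb{R}}}
\newcommand{\rd}{{\rr^3}}
\newcommand{\sS}{{\mathbb{S}^2}}
\newcommand{\e}{\epsilon}
\newcommand{\vip}{\vskip.2cm}
\newcommand{\ind}{{\mathbf 1}}
\newcommand{\intrd}{\int_{\rr^3}}
\newcommand{\dd}{{\rm d}}
\newcommand{\vs}{{v_*}}
\newcommand{\cA}{{\mathcal{A}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cT}{{\mathcal{T}}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Cercignani's conjecture along the flow]
{On the semigroup form of Cercignani's conjecture for the
homogeneous Boltzmann equation with hard potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cercignani conjectured that Boltzmann's entropy production dominates a multiple of the relative
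entropy. This fails as a functional inequality, and Desvillettes, Mouhot and Villani asked
whether it holds along solutions. We prove that it does for all hard potentials, with or without
cutoff. After any positive time, the constant is the same for all solutions. Without cutoff and
near equilibrium, it can be any number below twice the spectral gap. The key fact is that moments
are created conditionally on every tail event.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{The Boltzmann equation}

In a spatially homogeneous dilute gas, the velocity distribution $f_t$ obeys
\begin{equation}\label{be}
\partial_t f_t(v)=\intrd\int_\sS B(|v-\vs|,\cos\theta)
\big[f_t(v')f_t(v'_*)-f_t(v)f_t(\vs)\big]\dd\sigma\dd\vs ,
\end{equation}
where $v'=(v+\vs+|v-\vs|\sigma)/2$, $v'_*=v+\vs-v'$, and $\theta$ is the angle between $v-\vs$ and
$\sigma$. In view of the conservation laws, we work in the set $\cF$ of probability densities $f$
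on $\rd$ with $\int vf=0$ and $\int|v|^2f=1$. The equilibrium is
$M(v)=(3/2\pi)^{3/2}e^{-3|v|^2/2}$. The relative entropy and the entropy production of $f\in\cF$ are
$$
H(f)=\intrd f\log\frac fM\,\dd v,\qquad
D(f)=\frac14\intrd\intrd\int_\sS j(ff_*,f'f'_*)\,B\,\dd\sigma\dd\vs\dd v .
$$
Here $j(a,b)=(a-b)\log(a/b)\in[0,\infty]$, $j(0,0)=0$, and $f_*=f(\vs)$, $f'=f(v')$, $f'_*=f(v'_*)$.
Formally, $\frac{\dd}{\dd t}H(f_t)=-D(f_t)$. Cercignani \cite{c} conjectured that
\begin{equation}\label{cerc}
D(f)\geq\lambda H(f)
\end{equation}
for a suitable $\lambda>0$. Counterexamples are known for physical kernels. The
\emph{strong semigroup Cercignani conjecture} of Desvillettes-Mouhot-Villani
\cite[Section 2.7]{dmv} asks whether \eqref{cerc} holds, at all times, along the solutions of
\eqref{be}.

\subsection{Assumptions}

Throughout the paper, $\gamma\in(0,1]$ and
\begin{align*}
&(H_1)\qquad B(|v-\vs|,\cos\theta)\sin\theta=|v-\vs|^\gamma\beta(\theta)
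\quad\hbox{with $\beta:(0,\pi]\to\rr_+$ measurable,}\\
&(H_2)\qquad 0<\int_0^\pi\theta^2\beta(\theta)\dd\theta<\infty .
\end{align*}
This covers hard spheres and hard potentials with cutoff, where $\int\beta<\infty$. It also covers
repulsive forces in $r^{-s}$ with $s>5$, where $\gamma=(s-5)/(s-1)$ and $\beta(\theta)$ is of order
$\theta^{-1-\nu}$ with $\nu=2/(s-1)$. Replacing $\beta(\theta)$ by
$[\beta(\theta)+\beta(\pi-\theta)]\ind_{\{\theta\leq\pi/2\}}$ changes neither \eqref{be} nor $D$,
so we assume that $\beta$ vanishes on $(\pi/2,\pi]$.

\subsection{Weak solutions}

For $z\in\rd$, let $\varphi\in[0,2\pi)\mapsto\Gamma(z,\varphi)$ run at constant speed through the
circle of radius $|z|$ in $z^\perp$. As in \cite{f}, we write $\dd\sigma=\sin\theta\,\dd\theta\dd\varphi$ and
\begin{equation}\label{rep}
v'=v-s_\theta(v-\vs)+\frac{\sin\theta}2\Gamma(v-\vs,\varphi),\qquad s_\theta=\sin^2(\theta/2).
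\end{equation}
For $\phi\in C^2(\rd)$ we set, integrating first in $\varphi$,
$$
\cL\phi(v,\vs)=\int_0^\pi\!\int_0^{2\pi}[\phi(v')-\phi(v)]\dd\varphi\,\beta(\theta)\dd\theta,
\qquad \cA\phi(v,\vs)=\cL\phi(v,\vs)+\cL\phi(\vs,v).
$$
We also put $m_p(f)=\intrd|v|^pf(\dd v)$.

\begin{defi}
A weak solution is a weakly continuous family $(f_t)_{t\geq0}$ of probability measures on $\rd$,
with zero mean and $m_2(f_t)=1$, such that $\sup_{t\geq t_0}m_p(f_t)<\infty$ for all $p,t_0>0$
and, for all $\phi\in C^2_b(\rd)$ and $t>0$,
\begin{equation}\label{weak}
\frac{\dd}{\dd t}\intrd\phi(v)f_t(\dd v)=\intrd\intrd\cL\phi(v,\vs)|v-\vs|^\gamma f_t(\dd\vs)f_t(\dd v).
\end{equation}
\end{defi}

For the kernels listed above, Lu-Mouhot \cite{lm} construct such solutions from any normalized
initial measure. By symmetry, $\cL$ can be replaced by $\cA/2$ in \eqref{weak}. The moment bounds
allow test functions that depend smoothly on time, or that grow polynomially together with their
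first two derivatives.

\subsection{Main results}

The spectral gap $\lambda_*$ of the linearized operator is the infimum of
$$
\cE(p)=\frac14\intrd\intrd\int_\sS(p'+p'_*-p-p_*)^2MM_*\,B\,\dd\sigma\dd\vs\dd v
$$
over the unit vectors $p$ of $L^2(M)$ that are orthogonal to $1,v_1,v_2,v_3,|v|^2$.

\begin{thm}\label{mr}
Assume $(H_1)$ and $(H_2)$.
\vip
(i) For any $t_0>0$ there is $\lambda>0$, depending only on $\gamma,\beta,t_0$, such that for every
weak solution and every $t\geq t_0$ for which $f_t$ has a density,
\begin{equation}\label{main}
D(f_t)\geq\lambda H(f_t).
\end{equation}

(ii) If a weak solution satisfies $H(f_t)\leq H(f_0)<\infty$ for all $t\geq0$, then \eqref{main}
holds for all $t\geq0$, with some $\lambda>0$ depending on the solution.
\vip
(iii) Assume that $\int\beta=\infty$. For any $t_0>0$ and any $\lambda<2\lambda_*$ there is $\eta>0$,
depending only on $\gamma,\beta,t_0,\lambda$, such that every weak solution satisfies \eqref{main}
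whenever $t\geq t_0$ and $H(f_t)\leq\eta$.
\end{thm}

Point (ii) is the conjecture of \cite{dmv}. In (i), no bound on the entropy, the moments or the
smoothness of $f_0$ is involved, and the proof is constructive.

\vip
Suppose that $H(f_0)<\infty$ and that $H(f_t)+\int_s^tD(f_u)\dd u\leq H(f_s)$ whenever $s\leq t$.
This $H$-theorem is known with cutoff \cite{lu}. Without cutoff, the solutions of \cite{v98} satisfy
it for $s=0$, hence for all $s$ when uniqueness holds from time $s$ on; see \cite{fm,f} for $\nu<1$.
Then (i) gives
$$
H(f_t)\leq e^{-\lambda(t-s)}H(f_s)\qquad\hbox{for all }t\geq s\geq t_0 .
$$
If $\int\beta=\infty$, (iii) further gives $H(f_t)\leq Ce^{-\lambda t}H(f_0)$ for every
$\lambda<2\lambda_*$, where $C$ depends only on $\gamma,\beta,\lambda$ and an upper bound for $H(f_0)$.

\vip
Theorem \ref{mr} rests on two results. The first says that the creation of moments survives
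conditioning on $\{|v|\geq r\}$, however unlikely this event is.

\begin{thm}\label{tail}
Assume $(H_1)$ and $(H_2)$. For any $p>0$ and $t_0>0$ there is $A$, depending only on
$\gamma,\beta,p,t_0$, such that for every weak solution, every $t\geq t_0$ and every $r\geq0$,
$$
\int_{|v|\geq r}|v|^pf_t(\dd v)\leq A(1+r)^p\int_{|v|\geq r}f_t(\dd v).
$$
\end{thm}

The second says that this property is enough for \eqref{cerc}. For $A\geq1$, let
$$
\cT_A=\Big\{f\in\cF:\ \int_{|v|\geq r}|v|^4f\leq A(1+r)^4\int_{|v|\geq r}f\ \hbox{ for all }r\geq0\Big\}.
$$

\begin{thm}\label{stat}
Assume $(H_1)$ and $(H_2)$, and let $A\geq1$.
\vip
(i) There is $\lambda>0$, depending only on $\gamma,\beta,A$, such that \eqref{cerc} holds for all
$f\in\cT_A$.
\vip
(ii) If $\int\beta=\infty$, then for any $\lambda<2\lambda_*$ there is $\eta>0$ such that
\eqref{cerc} holds for all $f\in\cT_A$ with $H(f)\leq\eta$.
\end{thm}

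Densities in $\cT_A$ may be unbounded, vanish on open sets, or decay polynomially. What is excluded
is a group of fast particles with almost nothing between it and the bulk.

\subsection{References}

Inequality \eqref{cerc} was disproved by Bobylev \cite{b} for Maxwell molecules and by Wennberg
\cite{w97} for hard spheres. Bobylev-Cercignani \cite{bc} showed that for hard potentials with
cutoff it fails even under bounds on all polynomial moments and all Sobolev norms, together with a
Maxwellian lower bound.

\vip
On the positive side, Carlen-Carvalho \cite{cc} bounded $D$ from below by a nonlinear function of
$H$. After Toscani-Villani \cite{tv}, Villani \cite{v03} obtained $D\geq c_\e H^{1+\e}$ under
smoothness, moment and lower bound assumptions. He also proved \eqref{cerc} for the non-physical
kernels $B\geq1+|v-\vs|^2$. Bisi-Ca\~nizo-Lods \cite{bcl} proved the analogue of \eqref{cerc} for
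the linear Boltzmann equation.

\vip
Exponential convergence to $M$ is known, see Mouhot \cite{m} with cutoff and Tristani \cite{t}
without cutoff. These proofs use the spectral theory of the linearized operator and do not bound
$D(f_t)/H(f_t)$ at a given time. The survey \cite[Section 5]{dmv} reports no result on the strong
semigroup conjecture, and we do not know of a published one since. Silvestre \cite{s} recently
showed that $D(f_t)$ may increase, even for hard spheres, which obstructs an argument of
Bakry-\'Emery type.

\vip
Theorem \ref{tail} with $r=0$ is the classical creation of moments, see \cite{w97,lm}. Exponential
moments of order $\gamma$ are created with cutoff \cite{acgm,lm}. Fournier \cite{f} proved that
without cutoff the order rises to $\min\{2\gamma/(2-\nu),2\}$. All these bounds are absolute: they
do not compare the far tail of $f_t$ with the nearer one. Such a comparison is what we need, since
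$H(f_t)$ can be arbitrarily small.

\vip
Several of our tools come from earlier work. The Povzner computation in Section \ref{scm} follows
\cite{f}. In Section \ref{sh}, the use of a diffusion semigroup goes back to \cite{cc,tv}, the
monotonicity is of the kind found by Bennett-Bez-Carbery-Hundertmark \cite{bbch}, and the passage
from local to global stability along a flow is inspired by Dolbeault-Esteban-Figalli-Frank-Loss
\cite{deffl}. The Radon transform in Section \ref{sl} is used as by Wennberg \cite{w94}. The changes
of variables in Section \ref{ss} are those of the cancellation lemma \cite{advw}. Section \ref{sg}
treats fluctuations in the spirit of Bardos-Golse-Levermore \cite{bgl}.

\subsection{About optimality}

The condition $\gamma>0$ cannot be dropped, since for $\gamma\leq0$ some solutions converge more
slowly than any exponential \cite{b,ccl}. For $f=M(1+\e p)$, the ratio $D(f)/H(f)$ formally tends to
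$2\cE(p)/\int p^2M$ as $\e\to0$. We therefore expect the constant $2\lambda_*$ in Theorem
\ref{mr}-(iii) to be optimal, but we do not prove this. The next result shows that the known
exponential moments cannot replace Theorem \ref{tail}.

\begin{prop}\label{cex}
Assume $(H_1)$ and $(H_2)$. Suppose that $\beta(\theta)\leq\kappa\theta^{-1-\nu}$ for some $\kappa>0$
and $\nu\in(0,2)$, or that $\int\beta<\infty$, in which case we set $\nu=0$. Let $a>0$ and let
$\rho\in(0,2)$ satisfy $(2-\nu)(2-\rho)>2\gamma$. Then there are $c,C>0$ such that
$$
\inf\Big\{\frac{D(f)}{H(f)}:\ f\in\cF\setminus\{M\},\quad ce^{-3|v|^2}\leq f\leq C,\quad
\intrd e^{a|v|^\rho}f\leq C\Big\}=0 .
$$
\end{prop}

This applies to the created order $\rho=2\gamma/(2-\nu)$ as soon as $2\gamma+\nu<2$, hence to every
force in $r^{-s}$ with $s>5$. Taking $\rho$ small, it also shows that when $\gamma+\nu<2$, the
constant in Theorem \ref{mr}-(ii) must depend on the solution.

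\subsection{Plan}

Section \ref{scm} proves Theorem \ref{tail} and is the only one in which \eqref{weak} is used.
In Section \ref{sh} we bound the Hellinger distance to the Maxwellians by $D$.
Sections \ref{sl} and \ref{ss} treat large and small values of the entropy.
We prove Theorems \ref{stat}-(i) and \ref{mr}-(i)-(ii) in Section \ref{sp},
Theorems \ref{stat}-(ii) and \ref{mr}-(iii) in Section \ref{sg},
and Proposition \ref{cex} in Section \ref{sx}.

\subsection{Notation}

The positive constants $c,C$ may change from line to line. They depend only on $\gamma$, $\beta$ and
the fixed parameters of the statement at hand. We write $z=v-\vs$, $\br v=(1+|v|^2)^{1/2}$ and
$\beta_N(\theta)=\min\{\beta(\theta),N\sin\theta\}$. The average of $U$ over $\varphi$ is
$\overline U$. The $L^2$ norm and scalar product are $\|\cdot\|$ and $(\cdot,\cdot)$, and $|E|$ is
the Lebesgue measure of $E$. We recall that
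\begin{equation}\label{jj}
j(a,b)\geq4(\sqrt a-\sqrt b)^2,\qquad j(a,b)\geq\frac{\ell a}2\quad\hbox{if $\ell\geq1$ and $b\leq e^{-\ell}a$.}
\end{equation}
The function $\varrho(x)=(x\log x-x+1)/(\sqrt x-1)^2$ extends continuously to $[0,\infty)$, with
$\varrho\geq1$ and $\varrho(1)=2$. For $f\in\cF$,
\begin{equation}\label{hd}
H(f)=\intrd\varrho(f/M)(\sqrt f-\sqrt M)^2\dd v\ \geq\ \delta(f):=\|\sqrt f-\sqrt M\|^2 .
\end{equation}

\section{Conditional moments}\label{scm}

Fix a weak solution and set $T_t(r)=f_t(\{|v|\geq r\})$. From \eqref{rep} one gets, see the proof of
\cite[Lemma 4]{f},
\begin{equation}\label{en}
|v'|^2=(1-s_\theta)|v|^2+s_\theta|\vs|^2+\zeta,\qquad
|v'_*|^2=s_\theta|v|^2+(1-s_\theta)|\vs|^2-\zeta,
\end{equation}
where $\zeta=\sin\theta\;v\cdot\Gamma(z,\varphi)$ satisfies $|\zeta|\leq\theta|v||\vs|$ and
$\overline{\zeta^k}=0$ for odd $k$.

\vip
We first bound the moments of the far tail by the mass of a nearer tail in the recent past.

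\begin{lem}\label{crea}
Let $n\geq2$ be an integer. For all $r\geq0$ and $0<\tau\leq t$,
$$
\int_{|v|\geq2r}|v|^{2n}f_t(\dd v)\leq C\big[(1+r)^{2n}+\tau^{-2n/\gamma}\big]\sup_{s\in[t-\tau,t]}T_s(r).
$$
In particular, $m_{2n}(f_t)\leq C(1+t^{-2n/\gamma})$.
\end{lem}

\begin{proof}
Put $\phi_0(v)=|v|^{2n}$. Fix $\phi_1\in C^2(\rd)$ with $0\leq\phi_1\leq\phi_0$, $\phi_1=0$ on
$\{|v|\leq\sqrt2\}$ and $\phi_1=\phi_0$ on $\{|v|\geq2\}$. For $r>0$, put $\phi_r(v)=r^{2n}\phi_1(v/r)$.

\vip
{\it Step 1.} Let $|\vs|\leq|v|$. We raise both identities in \eqref{en} to the power $n$ and average
in $\varphi$. Apart from the four pure powers of $|v|^2$ and $|\vs|^2$, every remaining term is at most
$C\theta^2|v|^{2n-2}|\vs|^2$. Since $\int[1-(1-s_\theta)^n-s_\theta^n]\beta(\theta)\dd\theta>0$,
$$
\cA\phi_0(v,\vs)\leq-c|v|^{2n}+C|v|^{2n-2}|\vs|^2 .
$$
We have $\overline{v'-v}=-s_\theta z$ and $|v'-v|^2=s_\theta|z|^2$, so Taylor's formula gives
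$|\cA\chi|\leq C\|\nabla^2\chi\|_\infty|z|^2$ for any $\chi\in C^2_b$. Applying this to
$\chi=\phi_r-\phi_0$, we find
\begin{equation}\label{pov}
\cA\phi_r(v,\vs)\leq-c|v|^{2n}+C|v|^{2n-2}|\vs|^2+Cr^{2n-2}|v|^2 .
\end{equation}

{\it Step 2.} We claim that $|z|^\gamma\cA\phi_r(v,\vs)\leq\Theta(v,\vs)+\Theta(\vs,v)$ for all $v,\vs$, where
$$
\Theta(v,\vs)=\ind_{\{|v|\geq r\}}\big[-c|v|^{2n+\gamma}+C|v|^{2n}|\vs|^\gamma+Cr^{2n-2}|v|^{2+\gamma}\big]
$$
and $C\geq c$. By symmetry we may assume that $|\vs|\leq|v|$, and then $\Theta(\vs,v)\geq0$. If $|v|<r$,
all four velocities have norm less than $\sqrt2r$, and both sides vanish. If $|v|\geq r$, we use
\eqref{pov}, the bounds $|v|^\gamma-|\vs|^\gamma\leq|z|^\gamma\leq2|v|^\gamma$, and
$|v|^{2n-2+\gamma}|\vs|^2\leq|v|^{2n}|\vs|^\gamma$.

\vip
{\it Step 3.} Let $y(s)=\int\phi_r\,\dd f_s$. By \eqref{weak}, Step 2, the bound $m_\gamma(f_s)\leq1$ and
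Young's inequality,
$$
y'(s)\leq-c\int_{|v|\geq r}|v|^{2n+\gamma}f_s(\dd v)+C(1+r)^{2n+\gamma}T_s(r).
$$
Let $q=\sup_{[t-\tau,t]}T_s(r)$. There is nothing to prove if $q=0$. Otherwise, since $\phi_r$ vanishes
on $\{|v|<r\}$, H\"older's inequality shows that $Y=y/q$ satisfies
$$
Y'\leq-cY^{1+\gamma/2n}+C(1+r)^{2n+\gamma}\qquad\hbox{on }(t-\tau,t].
$$
Comparison with the supersolution $C(1+r)^{2n}+C(s-t+\tau)^{-2n/\gamma}$ gives the result.
The last assertion is the case $r=0$, $\tau=t$.
\end{proof}

We next bound the past tail by the present one. A particle of speed $R$ needs a time of order
$R^{-\gamma}$ to slow down, and the following argument exploits this with no additive error.

\begin{lem}\label{surv}
For any $t_0>0$ there is $\Lambda\geq2/t_0$, depending only on $\gamma,\beta,t_0$, such that for all
$t\geq t_0$ and $r\geq0$, setting $R=3^{1/\gamma}(1+r^2)^{1/2}$ and $\tau=R^{-\gamma}/\Lambda$,
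$$
\sup_{s\in[t-\tau,t]}T_s(R)\leq3T_t(r).
$$
\end{lem}

\begin{proof}
{\it Step 1.} Let $w(v)=\br v^{-\gamma}$. We show that there is $\Lambda\geq2/t_0$ such that
\begin{equation}\label{sup}
\intrd\cL w(v,\vs)|z|^\gamma f_u(\dd\vs)\leq\Lambda\qquad\hbox{for all $v\in\rd$ and $u\geq t_0/2$.}
\end{equation}
Write $X=\br v^2$, $Y=\br\vs^2$ and $X'=\br{v'}^2=X+\xi$. By \eqref{en}, $-\overline\xi\leq\theta^2X$ and
$|\xi|\leq C\theta XY$. Since $\theta\leq\pi/2$, we have $|v'-\vs|=\cos(\theta/2)|z|\geq|z|/\sqrt2$,
whence $X\leq CX'Y$. By Taylor's formula,
$$
w(v')-w(v)\leq-\frac\gamma2X^{-1-\gamma/2}\xi+\min\{X,X'\}^{-2-\gamma/2}\xi^2 .
$$
Therefore $\overline{w(v')}-w(v)\leq C\theta^2X^{-\gamma/2}Y^5$. As $|z|^\gamma\leq CX^{\gamma/2}Y$,
the left side of \eqref{sup} is at most $C(1+m_{12}(f_u))$. This is bounded by Lemma \ref{crea}.

\vip
{\it Step 2.} Let $\Phi$ be smooth, convex and nondecreasing, and set
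$\psi_u(v)=\Phi(\Lambda u-w(v))$. By convexity, $\cL\psi_u\geq-\Phi'(\Lambda u-w(v))\cL w$, while
$\partial_u\psi_u=\Lambda\Phi'(\Lambda u-w(v))$. By \eqref{weak} and \eqref{sup},
$u\mapsto\int\psi_u\,\dd f_u$ is nondecreasing on $[t_0/2,\infty)$. By uniform approximation, this
remains true for $\Phi(x)=(x-k)_+$, for any $k\in\rr$.

\vip
{\it Step 3.} Let $s\in[t-\tau,t]$, so that $s\geq t_0/2$ and $\Lambda(t-s)\leq R^{-\gamma}$. Step 2 with
$k=\Lambda s-2R^{-\gamma}$ gives
$$
R^{-\gamma}T_s(R)\leq\intrd(2R^{-\gamma}-w)_+\dd f_s\leq\intrd(3R^{-\gamma}-w)_+\dd f_t\leq3R^{-\gamma}T_t(r),
$$
because $w(v)<3R^{-\gamma}$ if and only if $|v|>r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tail}]
By H\"older's inequality, it suffices to treat $p=2n$ with $n\geq2$ an integer. Let $R$ and $\tau$ be as
in Lemma \ref{surv}. Since $\tau^{-2n/\gamma}=CR^{2n}$, Lemmas \ref{crea} and \ref{surv} give
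$$
\int_{|v|\geq r}|v|^{2n}f_t(\dd v)\leq(2R)^{2n}T_t(r)+CR^{2n}\sup_{s\in[t-\tau,t]}T_s(R)\leq C(1+r)^{2n}T_t(r).
\qedhere
$$
\end{proof}

\section{Distance to the Maxwellians}\label{sh}

For $G\in L^2(\rr^6)$, set $PG(v,\vs)=\frac1{4\pi}\int_\sS G(v',v'_*)\dd\sigma$. For $O\in SO(3)$, let
$U_O$ be the unitary operator induced by the isometry of $\rr^6$ which preserves $v+\vs$ and maps $z$ to
$Oz$. Then $P=\int U_O\,\dd O$, for the normalized Haar measure. So $P$ is an orthogonal projection,
and it commutes with multiplication by functions of $|z|$. We put $P^\perp=I-P$ and, for any
probability density $f$,
$$
\Delta(f)=\|P^\perp(\sqrt f\otimes\sqrt f)\|^2 .
$$
Let $M_{u,T}(v)=(2\pi T)^{-3/2}e^{-|v-u|^2/2T}$ and $\alpha(f)=\sup_{u,T}(\sqrt f,\sqrt{M_{u,T}})\in(0,1]$.
The supremum is attained, because $\sqrt{M_{u,T}}$ tends weakly to $0$ when $(u,T)$ leaves the compact
subsets of $\rd\times(0,\infty)$. Let $\mu$ be a maximizer and write
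\begin{equation}\label{dec}
\sqrt f=\alpha(f)\sqrt\mu+\phi,\qquad d(f):=\|\phi\|=\sqrt{1-\alpha(f)^2}.
\end{equation}
Differentiating in $(u,T)$, we see that $\phi$ is orthogonal to $\sqrt\mu$, $v_i\sqrt\mu$ and
$|v|^2\sqrt\mu$. Also $\|\sqrt f-\sqrt\mu\|^2=2(1-\alpha(f))\leq2d(f)^2$, and
$P^\perp(\sqrt\mu\otimes\sqrt\mu)=0$.

\begin{lem}\label{hell}
For every probability density $f$ on $\rd$, $d(f)^2\leq100\Delta(f)$.
\end{lem}

\begin{proof}
{\it Step 1.} We show that $\Delta(f)\geq d(f)^2/25$ if $d(f)\leq1/2$. By translation and dilation, we
may assume that $\mu=M_{0,1}$. We use the classical diagonalization for Maxwell molecules, see \cite{b}.
The operator $p\mapsto\frac1{4\pi}\intrd\int_\sS p(v')\mu(\vs)\dd\sigma\dd\vs$ on $L^2(\mu)$ is diagonal in
the Laguerre basis. On the elements of total degree $k$ and spherical degree $l$, with $k-l\in\{0,2,4,\dots\}$,
its eigenvalue is
$$
\kappa_{k,l}=2\int_0^1x^{k+1}P_l(x)\dd x,
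$$
where $P_l$ is the Legendre polynomial. The collision invariants correspond to $(0,0)$, $(1,1)$ and $(2,0)$.
For the other pairs, $\kappa_{2,2}=1/4$, $\kappa_{3,1}=1/3$, $\kappa_{3,3}=1/8$, and
$\kappa_{k,l}\leq2/(k+2)\leq1/3$ if $k\geq4$. Hence
$$
\|P(\phi\otimes\sqrt\mu)\|^2=\big(\phi\otimes\sqrt\mu,P(\phi\otimes\sqrt\mu)\big)\leq d(f)^2/3 .
$$
The function $S=\phi\otimes\sqrt\mu+\sqrt\mu\otimes\phi$ satisfies $\|S\|^2=2d(f)^2$ and
$PS=2P(\phi\otimes\sqrt\mu)$, so that $\|P^\perp S\|^2\geq2d(f)^2/3$. Since $\alpha(f)\geq\sqrt3/2$,
$$
\sqrt{\Delta(f)}=\|\alpha(f)P^\perp S+P^\perp(\phi\otimes\phi)\|\geq\frac{d(f)}{\sqrt2}-d(f)^2\geq\frac{d(f)}5 .
$$

{\it Step 2.} For $t>0$, let $g_t=f\star M_{0,t}$. We show that $\Delta(g_t)\leq\Delta(f)$. With
$F=f\otimes f$, we have $\Delta(f)=1-\int\big(\int_{\rr^6}\sqrt{F\,U_OF}\big)\dd O$. The kernel
$N_t=M_{0,t}\otimes M_{0,t}$ is radial on $\rr^6$, so $U_O(F\star N_t)=(U_OF)\star N_t$. By the
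Cauchy-Schwarz inequality,
$$
\sqrt{(F\star N_t)\,((U_OF)\star N_t)}\geq\sqrt{F\,U_OF}\star N_t ,
$$
and it suffices to integrate.

\vip
{\it Step 3.} Assume that $d(f)>1/2$. The map $t\mapsto\sqrt{g_t}$ is continuous from $[0,\infty)$ to $L^2$,
with $g_0=f$, and $\alpha$ is a Lipschitz function of $\sqrt f$. So $d(g_t)$ is continuous. It tends to $0$
as $t\to\infty$, because $\|g_t-M_{0,t}\|_{L^1}\to0$. Thus $d(g_t)=1/2$ for some $t$, and Steps 1 and 2 give
$\Delta(f)\geq\Delta(g_t)\geq1/100\geq d(f)^2/100$.
\end{proof}

\begin{lem}\label{hell2}
(i) Let $H_0>0$. If $f\in\cF$ and $H(f)\leq H_0$, then $d(f)^2\leq CD(f)$.
\vip
(ii) Let $A\geq1$. If $f\in\cF$ and $m_4(f)\leq A$, then $\delta(f)\leq Cd(f)^2$.
\end{lem}

\begin{proof}
We start with (i). Put $g=\sqrt f$, $G=g\otimes g$ and $d=d(f)$. The numbers
$\int[1-P_l(\cos\theta)]\beta_1(\theta)\dd\theta$, $l\geq1$, are positive and tend to $\int\beta_1>0$,
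so their infimum is positive. By \eqref{jj} and the Funk-Hecke formula on each collision sphere,
\begin{equation}\label{fh}
D(f)\geq c\int_{\rr^6}|z|^\gamma(P^\perp G)^2\dd v\dd\vs .
\end{equation}

It remains to handle small values of $|z|$. If $0<|E|<1$ and $k=\log(1/|E|)$, then, since $M\leq1$,
the entropy inequality gives $k\int_Ef\leq H(f)+\log\int e^{k\ind_E}M\leq H_0+\log2$. So there is
$\eta>0$, depending only on $H_0$, such that $f$ gives mass at most $800^{-2}$ to any ball of radius $\eta$.
Let $Z=\|\ind_{\{|z|\leq\eta\}}P^\perp G\|$. On the one hand,
$Z\leq\|\ind_{\{|z|\leq\eta\}}G\|\leq1/800$. On the other hand, \eqref{dec} gives
$$
P^\perp G=P^\perp(\phi\otimes g+g\otimes\phi-\phi\otimes\phi),
$$
whence $Z\leq d/400+d^2$. Using the first bound if $d\geq1/40$ and the second one otherwise, we get
$Z\leq d/20$. By Lemma \ref{hell}, $Z^2\leq\Delta(f)/4$. With \eqref{fh}, this yields
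$\frac34\Delta(f)\leq C\eta^{-\gamma}D(f)$, and Lemma \ref{hell} concludes.

\vip
For (ii), since $\delta(f)\leq2$, we may assume that $d=d(f)$ is small. Write $\mu=M_{u,T}$. As $f$ gives
mass at least $3/4$ to $\{|v|\leq2\}$, $\mu$ gives it mass at least $1/2$. This bounds $T$ and then $|u|$.
Writing $f-\mu=(\sqrt f-\sqrt\mu)(\sqrt f+\sqrt\mu)$, we obtain
$$
|u|+\big||u|^2+3T-1\big|\leq\intrd(|v|+|v|^2)|f-\mu|\leq Cd .
$$
Hence $|u|+|T-1/3|\leq Cd$. Since $(u,T)\mapsto\sqrt{M_{u,T}}\in L^2$ is Lipschitz near $(0,1/3)$, we find
$\|\sqrt\mu-\sqrt M\|\leq Cd$, and (ii) follows.
\end{proof}

\section{Large entropy}\label{sl}

The next bound is the reason why our constants do not depend on the entropy.

\begin{lem}\label{large}
Let $A\geq1$. If $f\in\cF$ and $m_4(f)\leq A$, then $H(f)\leq C(1+D(f))$.
\end{lem}

\begin{proof}
{\it Step 1.} We show that if $a\in L^2(\rd)$ is nonnegative and vanishes outside $E$, then for all $\vs$,
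\begin{equation}\label{rad}
\intrd\int_\sS|z|\,a(v)a(v')\dd\sigma\dd v\leq C|E|^{1/3}\|a\|^2 .
\end{equation}
By translation, we may take $\vs=0$. Let $\mathcal Ra(\omega,s)$ be the integral of $a$ over the plane
$\{x\cdot\omega=s\}$. We have $|v|\dd\sigma=4\delta_0(v'\cdot(v'-v))\dd v'$. Integrating first in $v$ and
writing $v'=s\omega$, we see that the left side of \eqref{rad} equals
$$
4\int_\sS\int_0^\infty s\,a(s\omega)\mathcal Ra(\omega,s)\dd s\dd\omega
\leq4\|a\|\,\|\mathcal Ra\|_{L^2(\sS\times\rr)} .
$$
Moreover,
$$
\|\mathcal Ra\|^2_{L^2(\sS\times\rr)}=2\pi\intrd\intrd\frac{a(x)a(y)}{|x-y|}\dd x\dd y
\leq2\pi\|a\|^2\sup_x\int_E\frac{\dd y}{|x-y|}\leq C|E|^{2/3}\|a\|^2 .
$$

{\it Step 2.} Put $g=\sqrt f$ and $G=g\otimes g$. For an integer $k\geq6$, let
$E_k=\{e^k\leq f<e^{k+1}\}$, $a=g\ind_{E_k}$ and $G_k=\ind_{\{|z|\geq1/2\}}a\otimes g$. We use
$2g_*g'_*\leq f_*+f'_*$, the symmetry between $(v,\vs)$ and $(v',v'_*)$, and \eqref{rad} with
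$|E_k|\leq e^{-k}$. This gives
$$
\|PG_k\|^2=(G_k,PG_k)\leq C\intrd f(\vs)\intrd\int_\sS|z|\,a(v)a(v')\dd\sigma\dd v\dd\vs\leq Ce^{-k/3}.
$$
Consequently $(G_k,PG)=(PG_k,G)\leq Ce^{-k/6}$.

\vip
{\it Step 3.} For any $v$, the function $\vs\mapsto|z|^2$ has mean $\br v^2$ under $f$, and second moment at
most $8A\br v^4$. By the Paley-Zygmund inequality, $\int_{|z|\geq1/2}f(\vs)\dd\vs\geq c$. Next,
$$
j(ff_*,f'f'_*)\geq\frac k{12}\Big[ff_*-e^{k/12}\sqrt{ff_*f'f'_*}\Big].
$$
Indeed, this follows from \eqref{jj} if $f'f'_*\leq e^{-k/6}ff_*$, and the bracket is nonpositive otherwise.
We integrate over $v\in E_k$ and $|z|\geq1/2$ against $\beta_1(\theta)\dd\theta\dd\varphi\leq\dd\sigma$, use
Step 2, and sum over $k$:
$$
\sum_{k\geq6}k\int_{E_k}f\leq CD(f)+C\sum_{k\geq6}ke^{-k/12}.
$$
This concludes, since $H(f)\leq C+\int f\log_+f$.
\end{proof}

\section{Small entropy}\label{ss}

By \eqref{hd}, the part of $H(f)$ coming from $\{f\leq KM\}$ is at most a constant times $\delta(f)$. We now
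estimate the other part. We fix $\theta_0\in(0,\pi/2)$ with $\int_{\theta_0}^{\pi/2}\beta>0$, and set
$$
b(K)=\int_{K^{-1/60}}^{\pi/2}\beta(\theta)\dd\theta .
$$

\begin{lem}\label{small}
Let $A\geq1$. There are $K_0\geq\max\{e,\theta_0^{-60}\}$ and $C$ such that for all $f\in\cT_A$ with
$\delta=\delta(f)>0$ and all $K$ with $K_0\leq K\leq1/\delta$, setting $h=f/M$,
$$
\int_{h>K}f\log h\leq C\Big(\frac1{b(K)}+\frac1{(\log K)^{\gamma/2}}\Big)D(f)+\frac{C\delta}{\log K}.
$$
\end{lem}

\begin{proof}
We take $K_0$ as large as needed, so that $\delta\leq1/K_0$ is small. We put $L=\log(1/\delta)\geq\log K$.

\vip
{\it Step 1.} Let $\tilde f=f\ind_{\{h>4\}}$. Since $f\leq4(\sqrt f-\sqrt M)^2$ on $\{h>4\}$, we have
$\int\tilde f\leq4\delta$. For $v\in\rd$, let
$$
V_v=\{\vs:\ |\vs|\leq1,\ |z|\geq1/2,\ h(\vs)\geq1/4\}.
$$
On the unit ball $M\geq1/15$. So $f_*\geq1/60$ on $V_v$, the set $\{|\vs|\leq1,h(\vs)<1/4\}$ has measure at
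most $60\delta$, and $|V_v|\geq3$. We equip $\Omega_v=V_v\times[0,2\pi)$ with the measure
$\dd\vs\dd\varphi/2\pi$, and we call $D_\theta(v)$ the integral of $j(ff_*,f'f'_*)$ over $\Omega_v$. Since
$|z|\geq c\br v$ on $V_v$,
\begin{equation}\label{loc}
D(f)\geq c\int_0^{\pi/2}\intrd\br v^\gamma D_\theta(v)\dd v\,\beta(\theta)\dd\theta .
\end{equation}
For fixed $\theta\in(0,\pi/2]$ and $\psi\geq0$, we also have
\begin{equation}\label{cv}
\intrd\overline{\psi(v')+\psi(v'_*)}\,\dd\vs\leq\frac{64}{\theta^3}\intrd\psi,\qquad
\intrd\overline{\psi(v')+\psi(v'_*)}\,\dd v\leq\frac{64}{\theta^3}\intrd\psi .
\end{equation}
Indeed, for fixed $v$, the image of $\dd\vs\dd\varphi/2\pi$ under $v'-v$ is rotation invariant, and
$|v'-v|=\sin(\theta/2)|z|$. This image is thus $\sin^{-3}(\theta/2)$ times the Lebesgue measure. The three other
cases are the same, with $\sin(\theta/2)$ or $\cos(\theta/2)$, and both are at least $\theta/\pi$.

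We split $\{h>K\}$ into
$$
W_1=\{h>K,\ \log f>\br v^2\},\qquad W_2=\{h>K,\ \log f\leq\br v^2\}.
$$
As $\log(1/M)\leq\frac32\br v^2$, we have $\log h\leq3\log f$ on $W_1$ and $\log h\leq3\br v^2$ on $W_2$.

\vip
{\it Step 2.} We show that
\begin{equation}\label{w1}
\int_{W_1}f\log h\leq CD(f)/b(K).
\end{equation}
Let $v\in W_1$, so that $f(v)\geq K^{1/3}$, and let $\theta\in[K^{-1/60},\pi/2]$. The set
$E=\{u:f(u)>f(v)^{1/4}\}$ has measure at most $f(v)^{-1/4}$. By \eqref{cv}, the part of $\Omega_v$ where
$v'\in E$ or $v'_*\in E$ has measure at most $64K^{1/20-1/12}\leq1$. On the rest of $\Omega_v$,
$$
f'f'_*\leq f(v)^{1/2}\leq f(v)^{-1/4}ff_* .
$$
By \eqref{jj}, $D_\theta(v)\geq cf(v)\log f(v)$, and \eqref{w1} follows from \eqref{loc}.

\vip
{\it Step 3.} We show that
\begin{equation}\label{w2}
\int_{W_2}f\min\{\log h,L\}\leq\frac{CD(f)}{(\log K)^{\gamma/2}}+\frac{C\delta}{\log K}.
\end{equation}
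Let $v\in W_2$ and $\theta\in[\theta_0,\pi/2]$. Set $\e=\theta_0^2/128\leq1/4$ and
$\ell=\ell(v)=\e\min\{\log h(v),L\}$. Then $\ell\geq\e\log K$ is large, and $|v|^2\geq\frac14\log h(v)$.
For $|\vs|\leq1$, both $|v'|$ and $|v'_*|$ are at least
$$
\sin(\theta/2)(|v|-1)-1\geq\theta_0|v|/4\geq\sqrt{2\ell}.
$$
Hence $4M(v')$ and $4M(v'_*)$ are at most $e^{-2\ell}/60$. The set $E=\{u:\tilde f(u)>e^{-2\ell}/60\}$ has
measure at most $240\,\delta e^{2\ell}\leq240\sqrt\delta$. By \eqref{cv}, outside a part of $\Omega_v$ of measure
at most $1$, neither $v'$ nor $v'_*$ is in $E$, so that
\begin{equation}\label{both}
\max\{f',f'_*\}\leq e^{-2\ell}/60\leq e^{-2\ell}f_* .
\end{equation}
We claim that whenever \eqref{both} holds on $\Omega_v$,
\begin{equation}\label{alt}
j(ff_*,f'f'_*)\geq\frac\ell{120}\Big[f(v)-e^{-\ell}\big(\tilde f(v')+\tilde f(v'_*)\big)\Big].
\end{equation}
This follows from \eqref{jj} if $f'f'_*\leq e^{-\ell}ff_*$. In the opposite case, \eqref{both} forces
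$\min\{f',f'_*\}>e^\ell f(v)$. Moreover, since $M'M'_*=MM_*$, we then have
$h'h'_*>e^{-\ell}hh_*\geq K^{3/4}/4\geq16$, so that $h'>4$ or $h'_*>4$. The bracket in \eqref{alt} is thus
negative, and the claim is proved.

Integrating \eqref{alt} and using $\ell e^{-\ell}\leq1/\ell\leq C/\log K$, we get
$$
\ell(v)f(v)\leq CD_\theta(v)+\frac C{\log K}\int_{|\vs|\leq1}\overline{\tilde f(v')+\tilde f(v'_*)}\,\dd\vs .
$$
By the second inequality in \eqref{cv}, the integral over $v$ of the last term is at most $C\delta/\log K$.
We integrate over $v\in W_2$, then against $\beta$ over $[\theta_0,\pi/2]$. Since $\br v^2\geq\frac13\log K$ on
$W_2$, \eqref{loc} gives \eqref{w2}.

\vip
{\it Step 4.} Set $r=2\sqrt L$. On $W_2\cap\{|v|<r\}$ we have $\log h\leq15L$, so that
$\log h\leq15\min\{\log h,L\}$. This region is therefore controlled by \eqref{w2}. For the remaining one, we use
that $f\in\cT_A$. By the Cauchy-Schwarz inequality,
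$$
\int_{W_2\cap\{|v|\geq r\}}f\log h\leq3\int_{|v|\geq r}\br v^2f\leq CL\int_{|v|\geq r}f .
$$
We have $\int_{|v|\geq r}M\leq Ce^{-r^2}=C\delta^4$. Separating the cases $h\leq e^L$ and $h>e^L\geq K$,
$$
L\int_{|v|\geq r}f\leq CL\delta^3+\int_{h>K}f\min\{\log h,L\}.
$$
Finally $L\delta^3\leq\delta/\log K$, and the last integral is bounded by the sum of the left sides of \eqref{w1}
and \eqref{w2}.
\end{proof}

\section{The linear inequality}\label{sp}

\begin{proof}[Proof of Theorem \ref{stat}-(i)]
Let $f\in\cT_A$ with $f\neq M$. Taking $r=0$ in the definition of $\cT_A$, we see that $m_4(f)\leq A$.
Let $\e_0\in(0,1]$, to be chosen. If $D(f)\geq\e_0$, Lemma \ref{large} gives
$H(f)\leq C(1+1/\e_0)D(f)$.

Assume now that $D(f)\leq\e_0$. By Lemma \ref{large}, $H(f)\leq H_0$, where $H_0$ depends only on
$\gamma,\beta,A$. Lemma \ref{hell2} then gives $\delta(f)\leq C_1D(f)$, with $C_1$ independent of $\e_0$. We
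choose $\e_0$ so that $C_1\e_0\leq1/K_0$. By \eqref{hd}, the bound $x\log x-x+1\leq x\log x$ for $x\geq1$, and
Lemma \ref{small} with $K=K_0$,
$$
H(f)\leq\Big(\sup_{[0,K_0]}\varrho\Big)\delta(f)+\int_{f>K_0M}f\log\frac fM\leq C\big(\delta(f)+D(f)\big)\leq CD(f).
\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{mr}-(i)-(ii)]
By Theorem \ref{tail} with $p=4$, there is $A$, depending only on $\gamma,\beta,t_0$, such that $f_t\in\cT_A$
whenever $t\geq t_0$ and $f_t$ has a density. So (i) follows from Theorem \ref{stat}-(i).

\vip
We turn to (ii). If $f_0=M$, then $H(f_t)=0$ for all $t$ and there is nothing to prove. Otherwise, we claim that
$\inf_{t\in[0,t_0]}D(f_t)>0$ for some $t_0>0$. If not, there are $t_n\geq0$ with $t_n\to0$ and $D(f_{t_n})\to0$.
By Lemma \ref{hell2}-(i), there are Maxwellians $\mu_n$ with $\|f_{t_n}-\mu_n\|_{L^1}\to0$, and these converge
weakly to $f_0$. A weak limit of Maxwellians which has a density is a Maxwellian, so $f_0=M$, a contradiction.
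Since $H(f_t)\leq H(f_0)$, \eqref{main} holds on $[0,t_0]$ with some $\lambda>0$, and (i) covers $[t_0,\infty)$.
\end{proof}

\section{The constant near equilibrium}\label{sg}

Let $\cE_N$ be defined as $\cE$, with $|z|^\gamma\beta(\theta)$ replaced by
$\min\{|z|^\gamma,N\}\beta_N(\theta)$. The corresponding kernel $B_N$ is bounded. By Grad's theorem \cite{g},
for $\phi\in L^2(\rd)$,
\begin{equation}\label{grad}
\cE_N(\phi/\sqrt M)=\intrd a_N\phi^2+(\phi,\mathcal K_N\phi),
\end{equation}
where $\mathcal K_N$ is a compact operator on $L^2(\rd)$ and
$a_N(v)=\intrd\int_\sS B_NM_*\dd\sigma\dd\vs\geq c\int\beta_N$.

\begin{proof}[Proof of Theorems \ref{stat}-(ii) and \ref{mr}-(iii)]
As in Section \ref{sp}, the second statement follows from the first one and Theorem \ref{tail}. Assume that
$\int\beta=\infty$. Consider $f_n\in\cT_A$ with $H_n=H(f_n)\to0$ and $D(f_n)<\lambda H_n$. We have to show that
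$\lambda\geq2\lambda_*$. Put $\phi_n=(\sqrt{f_n}-\sqrt M)/\sqrt{H_n}$. By \eqref{hd}, $\|\phi_n\|\leq1$, so we may
assume that $\phi_n$ converges weakly to some $\phi$ in $L^2$.

\vip
{\it Step 1.} We show that $\phi_n\to\phi$ strongly and that $4\cE(\phi/\sqrt M)\leq\lambda$. We have
$$
\sqrt{f_n}\otimes\sqrt{f_n}=\sqrt M\otimes\sqrt M+\sqrt{H_n}\big(\phi_n\otimes\sqrt M+\sqrt M\otimes\phi_n\big)
+H_n\,\phi_n\otimes\phi_n .
$$
The seminorm $G\mapsto(\int(G(v',v'_*)-G(v,\vs))^2B_N)^{1/2}$ is bounded on $L^2(\rr^6)$ and vanishes at
$\sqrt M\otimes\sqrt M$. By \eqref{jj} and the triangle inequality, for some $C_N$,
$$
\sqrt\lambda\geq\sqrt{D(f_n)/H_n}\geq2\,\cE_N(\phi_n/\sqrt M)^{1/2}-C_N\sqrt{H_n}.
$$
Expanding the quadratic form around $\phi$ and using \eqref{grad}, we obtain
$$
\lambda\geq4\cE_N(\phi/\sqrt M)+c\Big(\int\beta_N\Big)\limsup_n\|\phi_n-\phi\|^2 .
$$
As $N\to\infty$, $\int\beta_N\to\infty$ and $\cE_N$ increases to $\cE$, whence both claims.

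\vip
{\it Step 2.} For $\chi\in\{1,v_1,v_2,v_3,|v|^2\}$, we have $\int\phi_n(\sqrt{f_n}+\sqrt M)\chi=0$. Since
$m_4(f_n)\leq A$, the functions $\chi\sqrt{f_n}$ are bounded in $L^2$, and they converge weakly to
$\chi\sqrt M$. By Step 1, $(\phi,\chi\sqrt M)=0$. Hence $\lambda\geq4\lambda_*\|\phi\|^2$.

\vip
{\it Step 3.} It remains to check that $\|\phi\|^2\geq1/2$. Let $h_n=f_n/M$ and fix $K\geq K_0$. Since
$0<\delta(f_n)\leq H_n\to0$, Lemma \ref{small} applies for large $n$. Dividing \eqref{hd} by $H_n$, we find
$$
1\leq\int_{h_n\leq K}\varrho(h_n)\phi_n^2+C\lambda\Big(\frac1{b(K)}+\frac1{(\log K)^{\gamma/2}}\Big)+\frac C{\log K}.
$$
Now $\phi_n^2\to\phi^2$ in $L^1$, $h_n\to1$ locally in measure, and $\varrho$ is continuous with $\varrho(1)=2$.
So the integral tends to $2\|\phi\|^2$. We conclude by letting $K\to\infty$, since $b(K)\to\infty$.
\end{proof}

\section{A counterexample}\label{sx}

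\begin{proof}[Proof of Proposition \ref{cex}]
Let $R$ be large and $L=4aR^\rho$, so that $3\log R\leq L\leq R^2/100$. We set
$$
q(v)=R^{-3}\exp\big[-L-L(|v|^2/R^2-1)_+\big],\qquad F=\max\{M,q\}.
$$
For each $p\geq0$, we have $\int\br v^pq\leq C_pe^{-L}R^p$, which tends to $0$ as $R\to\infty$.

\vip
{\it Step 1.} We show that $D(F)\leq Ce^{-L}R^{\gamma+\nu}L^{1-\nu/2}$. Let $X=\log(FF_*/F'F'_*)$. By the
symmetry between $(v,\vs)$ and $(v',v'_*)$,
$$
D(F)=\frac12\int\ind_{\{X>0\}}FF_*X(1-e^{-X})B .
$$
If $F=M$ at both $v$ and $\vs$, then $X\leq0$. Thus $\ind_{\{X>0\}}FF_*\leq qF_*+Fq_*$ and, by symmetry,
$$
D(F)\leq\int qF_*\min\{|X|,X^2\}B .
$$
Write $\log F(v)=\Phi(|v|^2)$. The function $\Phi(x)+Lx/R^2$ takes its values in $[-2L,0]$, so that
$|X|\leq4L$ by conservation of energy. Also, $\Phi$ is $\frac32$-Lipschitz. By \eqref{en},
$|X|\leq3(x^2+x|\vs|)$, where $x=\theta(|v|+|\vs|)$. Separating the cases $x\leq1$ and $x\geq1$, we get
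$$
\min\{|X|,X^2\}\leq C\min\{L,\theta^2\br v^2\br\vs^4\}.
$$
The integral of the right side against $\beta$ is at most $CL^{1-\nu/2}\br v^\nu\br\vs^{2\nu}$. Hence
$$
D(F)\leq CL^{1-\nu/2}\intrd\br v^{\gamma+\nu}q\intrd\br v^{\gamma+2\nu}F\leq Ce^{-L}R^{\gamma+\nu}L^{1-\nu/2}.
$$

{\it Step 2.} Let $m=\int F$, $\tau^2=m^{-1}\int|v|^2F$ and $f(v)=m^{-1}\tau^3F(\tau v)$. Then $f\in\cF$, and
$m,\tau\to1$ as $R\to\infty$. We have $D(f)=m^{-2}\tau^{-\gamma}D(F)$ and $ce^{-3|v|^2}\leq f\leq C$. Since
$2a|v|^\rho\leq\frac L2[1+(|v|^2/R^2-1)_+]$ and $\rho<2$,
$$
\intrd e^{a|v|^\rho}f\leq\intrd e^{2a|v|^\rho}(M+q)\leq C .
$$

{\it Step 3.} The shell $\{R/2\leq\tau|v|\leq R\}$ carries a mass at least $ce^{-L}$ under $f$. On this shell,
$f\geq e^{-3L}$ and $M\leq e^{-3R^2/16}$, so that $\log(f/M)-1\geq R^2/8$. Since $f\log(f/M)-f+M\geq0$
everywhere, $H(f)\geq ce^{-L}R^2$. Altogether,
$$
\frac{D(f)}{H(f)}\leq CR^{\gamma+\nu-2}L^{1-\nu/2}=CR^{\gamma-(2-\nu)(2-\rho)/2},
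$$
which tends to $0$ as $R\to\infty$.
\end{proof}

\end{document}
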